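\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\overline{\mathcal{P}}}
\newcommand{\bB}{\overline{\mathcal{B}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\aCH}{\widehat{\mathrm{CH}}}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\epsilon}
\newcommand{\hh}{\hat h}
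\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Height pairing in families of abelian varieties]{The Beilinson--Bloch height pairing in families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Beilinson--Bloch height pairing of cycles of any dimension on the fibers of an abelian scheme is the height function of an adelic line bundle on the base. Its curvature is the Hodge norm of the derivative of the normal function. We determine the exact locus on which this height dominates a Weil height of the base, and show that it is Zariski open. There the Northcott property holds, and Beilinson's Hodge index inequality holds outside a set of bounded height. As an application, we extend Silverman's specialization theorem to Chow groups of abelian varieties and of products of curves.
\end{abstract}

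\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $S$ be a smooth irreducible quasi-projective variety over $\Qb\subset\C$. Let $\pi\colon A\to S$ be an abelian scheme of relative dimension $g$, with a symmetric, rigidified, relatively ample line bundle $L$. Fix a Weil height $h\ge 1$ on $S(\Qb)$ attached to an ample class on a compactification of $S$. We ask how the height of an algebraic cycle on the fiber $A_s$ depends on $s$.

For sections over a curve, the answer is due to Silverman \cite{Sil} and Tate \cite{Tate}. If no multiple of a section is constant, its N\'eron--Tate height grows like $h$, so the section stays non-torsion outside a set of bounded height. The local side of such a statement is the behavior of a height pairing near degenerate fibers. At the Archimedean place this was studied by Holmes--de Jong \cite{HdJ} for divisors on curves, by Brosnan--Pearlstein \cite{BP} for cycles, and by Cao \cite{Cao} for differential forms. Here we prove the global statement, for cycles of every dimension and bases of every dimension.

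Fix $0\le d\le g-1$ and put $k=2d+1$. Let
\[
\cP=(p_1+p_2)^*L-p_1^*L-p_2^*L
\]
be the Poincar\'e bundle on $A\times_SA$, and let $\bP$ be $\cP$ with its canonical adelic metric. For a $d$-cycle $W$ on a fiber, let $W_{(1)}$ be its Beauville component on which $[n]_*$ acts by $n^k$, and put
\[
\star W=\frac{(-1)^d}{k!}\,p_{1*}\bigl(c_1(\cP)^k\cdot p_2^*W\bigr)\in\CH^{d+1}(A_s).
\]
Both $W_{(1)}$ and $\star W$ are homologically trivial. The operator $\star$ is a piece of the Fourier transform, and it plays the role of the Hodge star.

\begin{definition}[Height pairing]\label{def:pairing}
For $d$-cycles $Z,W$ on a fiber $A_s$, $s\in S(\Qb)$, set
\[
(Z,W)=\frac{(-1)^d}{k!}\,\bP^{\,k}\cdot(Z\times W),\qquad \hh(Z)=(Z,Z).
\]
\end{definition}

A \emph{family of $d$-cycles} is a formal $\Q$-linear combination $Z=\sum c_i[\rho_i\colon Y_i\to A]$, where each $Y_i$ is smooth and projective of relative dimension $d$ over $S$ and $\rho_i$ is an $S$-morphism. Its fibers are $Z_s=\sum c_i\rho_{i*}[Y_{i,s}]$. By resolution of singularities, every $d$-cycle on the generic fiber comes from such a family after shrinking $S$.

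The Abel--Jacobi images of the cycles $Z_{s,(1)}$ form the \emph{normal function} $\nu_Z$. The intermediate Jacobians are the real tori $H_k(A_s,\R)/H_k(A_s,\mathbb Z)$, which form a flat bundle. So $\nu_Z$ has a derivative
\[
\zeta_Z\colon T_sS\to H_k(A_s,\R).
\]

\begin{theorem}[Theorems \ref{thm:BB} and \ref{thm:bundle}]\label{thm:A}\mbox{}
\begin{enumerate}
\item The number $(Z,W)$ depends only on the classes of $Z_{(1)}$ and $W_{(1)}$ in the Chow group. It equals the Beilinson--Bloch pairing $\langle Z,\star W\rangle$ whenever the latter is defined.
\item For two families $Z,W$, the function $s\mapsto(Z_s,W_s)$ is the height function of an integrable adelic $\Q$-line bundle $\bB(Z,W)$ on $S$. The curvature of $\bB(Z,Z)$ is semipositive, and its kernel is the kernel of $\zeta_Z$.
\end{enumerate}
\end{theorem}

\begin{remark}
The pairing $\langle\,,\rangle$ was constructed conditionally by Beilinson \cite{Bei} and Bloch \cite{Blo}, and unconditionally for abelian varieties by K\"unnemann \cite{Kun}. For $d=0$, $\hh([x])$ is twice the N\'eron--Tate height of $x$. If $Z=Z_{(1)}$ is primitive of codimension $p$, then $\star Z$ is a positive multiple of $(-1)^pL^{g+1-2p}\cdot Z$ \cite{Bea2}. So $\hh\ge0$ is the inequality in Beilinson's Hodge index conjecture. Beauville's conjectures \cite{Bea} predict that the other components of a homologically trivial cycle do not contribute to the pairing.
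\end{remark}

Our main result describes where $\hh$ is large. Let $\Lambda$ be a finite-dimensional $\Q$-vector space of families of $d$-cycles, and fix a norm $|\cdot|$ on $\Lambda_\R$. Call an irreducible $\Qb$-subvariety $T\subset S$ of positive dimension \emph{degenerate} if, for some non-zero $Z\in\Lambda_\R$, the restriction of $\zeta_Z$ to $T$ has a non-zero kernel at every smooth complex point. Let $S^{\deg}$ be the union of the degenerate subvarieties.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:B}
The set $S^{\deg}$ is Zariski closed, and it equals $S$ only if $S$ itself is degenerate. There are $\delta,C>0$ such that
\[
\bigl(\delta h(s)-C\bigr)|Z|^2\le\hh(Z_s)\le C\,h(s)\,|Z|^2
\]
for all $Z\in\Lambda_\R$ and all $s\in(S\setminus S^{\deg})(\Qb)$. No lower bound of this form holds on a dense open subset of a degenerate subvariety.
\end{theorem}

Thus, off $S^{\deg}$, the Beilinson--Bloch height has the Northcott property, and it is positive definite on $\Lambda$ outside a set of bounded height. This has a consequence in which the pairing does not appear.

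\begin{corollary}[Corollaries \ref{cor:spec} and \ref{cor:curve}]\label{cor:C}
The points $s\in(S\setminus S^{\deg})(\Qb)$ at which the specialization map $\Lambda\to\CH_d(A_s)$ is not injective form a set of bounded height. In particular, only finitely many of them have degree below a given bound. If $S$ is a curve, then $S^{\deg}$ is empty as soon as no non-zero element of $\Lambda$ has a locally constant normal function.
\end{corollary}

The same holds for cycles on fiber products of curves. For Hodge generic fibers there is a version modulo algebraic equivalence (Corollary \ref{cor:griffiths}).

\begin{remark}
For $d=0$, inequalities of this type over bases of any dimension are due to Dimitrov--Gao--Habegger \cite{DGH} and Yuan--Zhang \cite{YZ}. Algebraically trivial cycles reduce to this case.

The closest earlier work is that of Gao--Zhang \cite{GZ}. They proved the height inequality and the Northcott property for the Ceresa and Gross--Schoen cycles on the moduli space of curves. Their adelic line bundle comes from Zhang's formula \cite{Zha10} in terms of the dualizing sheaf, which is special to these cycles. They also proved, by o-minimal methods, that degeneracy loci of general normal functions are closed. We follow their strategy of passing from the curvature to a height inequality. As far as we know, Theorems \ref{thm:A}(2) and \ref{thm:B} are new for all other cycles that are not algebraically trivial, even when $S$ is a curve.
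\end{remark}

\begin{remark}
The idea of reaching the pairing on one abelian variety through the Fourier transform and Tate's limit goes back to Bloch \cite{Blo}. The curvature in Theorem \ref{thm:A} is that of Hain's biextension metric \cite{Hai}. For a section of an elliptic K3 surface it is proportional to the current-valued pairing of Filip--Tosatti \cite{FT}, whose potential is studied in \cite{Cao}.

We do not prove that $\hh\ge0$ at points of small height. Over a curve our error term is $o(h)$, where Tate's is $O(1)$; see Question \ref{q:tate}.
\end{remark}

The proof runs as follows. Under $W\mapsto[n]_*W$, the measures obtained by integrating $c_1(\bP)^k$ along $W$ are multiplied by $n^{2d+1}$, while their mass is bounded by the degree, which grows like $n^{2d}$. So they vanish at every place. This removes the vertical correction terms that make the Beilinson--Bloch pairing hard to control in a family, in particular at primes of bad reduction. The pairing then becomes a Deligne pairing of $k$ copies of $\bP$. This bundle is not known to be nef in the arithmetic sense, but its curvature at infinity is semipositive, and we show that this is enough for a height inequality.

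Section \ref{sec:prep} recalls the results we use. Section \ref{sec:fiber} treats a single abelian variety, and Section \ref{sec:curv} constructs $\bB(Z,W)$ and computes its curvature. Theorem \ref{thm:B} is proved in Section \ref{sec:ineq}, and the applications are in Section \ref{sec:app}.

\subsection*{Notation and conventions}
Chow groups have rational coefficients, and line bundles are written additively. We use $\ddc=\frac{i}{2\pi}\partial\bar\partial$. Objects over $\Qb$ are descended to a number field $K$, and arithmetic intersection numbers are divided by $[K:\Q]$. Any two choices of $h$ bound each other on $S(\Qb)$ up to a constant factor, so the choice does not matter in Theorem \ref{thm:B}.

\section{Technical Preparation}\label{sec:prep}

\subsection{Adelic line bundles}
Let $X$ be a projective variety of dimension $n$ over $K$, and let $\bar H_0,\dots,\bar H_n$ be integrable adelic line bundles on $X$ \cite{Zha95}. At each place $v$ there is a signed measure $c_1(\bar H_1)_v\cdots c_1(\bar H_n)_v$ on $X_v^{\rm an}$. It is multilinear and satisfies the projection formula. For semipositive metrics it is positive, of mass $H_1\cdots H_n$. For a non-zero rational section $\sigma$ of $H_0$, the function $\log\|\sigma\|_v$ is integrable, and by \cite{CLT}
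\begin{equation}\label{eq:induction}
\begin{split}
\bar H_0\cdots\bar H_n\cdot X={}&\bar H_1\cdots\bar H_n\cdot\dv\sigma\\
&-\sum_v n_v\int\log\|\sigma\|_v\,c_1(\bar H_1)_v\cdots c_1(\bar H_n)_v ,
\end{split}
\end{equation}
where $n_v=[K_v:\Q_v]/[K:\Q]$.

On quasi-projective varieties we use the adelic line bundles of Yuan--Zhang \cite{YZ}. We need two facts about them.

\begin{theorem}[{\cite[Chapter 4]{YZ}}]\label{thm:deligne}
Let $Y\to S$ be projective and flat of relative dimension $n$, and let $\bar H_0,\dots,\bar H_n$ be integrable adelic line bundles on $Y$. Their Deligne pairing is an integrable adelic line bundle $\langle\bar H_0,\dots,\bar H_n\rangle_{Y/S}$ on $S$. Its class is the direct image of $H_0\cdots H_n$, and its height at $s$ is $\bar H_0\cdots\bar H_n\cdot Y_s$. If $Y\to S$ and the Archimedean metrics are smooth, its Archimedean metric is smooth, with curvature $\int_{Y/S}c_1(\bar H_0)\wedge\dots\wedge c_1(\bar H_n)$.
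\end{theorem}

The second fact restates the definition of an adelic line bundle as a Cauchy sequence of models for the boundary topology \cite[Chapter 2]{YZ}, after resolving the singularities of the models.

\begin{lemma}\label{lem:approx}
Let $\bar M$ be an $\R$-linear combination of adelic line bundles on $S$. There are a smooth projective compactification $S_1$ of $S$ and an effective divisor $E$ supported on $S_1\setminus S$ with the following property. For every $\eps\in(0,1]$ there are a smooth projective compactification $S_\eps$ dominating $S_1$ and an $\R$-line bundle $M_\eps$ on $S_\eps$ extending $M$, such that:
\begin{enumerate}
\item $|h_{\bar M}-h_{M_\eps}|\le\eps\,h_E+O_\eps(1)$ on $S(\Qb)$;
\item $\bigl|\log(\|\cdot\|^2/\|\cdot\|_\eps^2)\bigr|\le\eps\,g_E+O_\eps(1)$ on $S(\C)$, where $\|\cdot\|$ is the Archimedean metric of $\bar M$, $\|\cdot\|_\eps$ is a smooth metric on $M_\eps$, and $g_E=-\log\|s_E\|^2$ for a smooth metric on $\mathcal O(E)$;
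\item $M_1+2E-M_\eps$ is pseudo-effective.
\end{enumerate}
\end{lemma}

Here and below, pull-backs to higher compactifications are left implicit. Taking $\eps=1$ in (1) gives $|h_{\bar M}|\le Ch$.

\subsection{Canonical metrics and flat forms}\label{ss:canonical}
The bundle $L$ has a nef adelic extension $\bar L$ with $[2]^*\bar L=4\bar L$ \cite[Chapter 6]{YZ}. Put $\bP=(p_1+p_2)^*\bar L-p_1^*\bar L-p_2^*\bar L$. By the theorem of the cube and the uniqueness of canonical metrics, on each fiber we have
\begin{equation}\label{eq:scaling}
(1\times[n])^*\bP=n\,\bP=([n]\times1)^*\bP .
\end{equation}

Over a contractible open set $U\subset S(\C)$, the family $A$ is a product $U\times\mathbb T$ as a family of real Lie groups, and the slices $U\times\{x\}$ are complex submanifolds. A class $\eta\in H^*(A_s,\C)$ is represented by an invariant form on $\mathbb T$. We call its pull-back to $U\times\mathbb T$ the \emph{flat form} of $\eta$, and denote it by $\eta$ again. Since the slices are complex, a class of Hodge type $(a,b)$ on $A_s$ has a flat form of type $(a,b)$ at all points of $A_s$.

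The Archimedean metric of $\bar L$ is smooth, and its curvature is the flat form of $c_1(L_s)$. Choose a basis $e_j$ of $H^{1,0}(A_s)$ with $c_1(L_s)=i\sum e_j\wedge\bar e_j$, and write $e_j'=p_1^*e_j$, $e_j''=p_2^*e_j$. Then
\begin{equation}\label{eq:poincare}
c_1(\bP)=i\sum_j\bigl(e_j'\wedge\bar e_j''+e_j''\wedge\bar e_j'\bigr).
\end{equation}

By \cite{Bea}, the operators $[n]_*$ on $\CH_d(A_s)$ are simultaneously diagonalizable, with eigenvalues $n^j$, $0\le j\le 2g$. Hence $Z_{(1)}=P([2]_*)Z$, where $P$ is the interpolation polynomial with $P(2^k)=1$ and $P(2^j)=0$ for the other $j$. This formula also defines $Z_{(1)}$ for a family. Since $[n]_*$ acts by $n^{2d}$ on $H_{2d}$, the cycle $Z_{(1)}$ is homologically trivial. Likewise $[n]^*{\star W}=n^k\,{\star W}$, so $\star W$ is homologically trivial. By Fourier inversion, every class $\alpha\in\CH^{d+1}(A_s)$ with $[n]^*\alpha=n^k\alpha$ has the form $\star W$.

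\subsection{The Beilinson--Bloch pairing}\label{ss:BB}
Let $\mathcal X$ be a regular, projective and flat scheme over $\mathcal O_K$. Bost--Gillet--Soul\'e \cite[\S2.3]{BGS} define a real number $(x\,|\,\Gamma)$ for $x\in\aCH^p(\mathcal X)$ and a cycle $\Gamma$ of dimension $p$ on $\mathcal X$. We write $\omega(x)$ for the curvature form of $x$, and suppress the factor $[K:\Q]$. We use the following properties:
\begin{itemize}
\item $(q^*x\,|\,\Gamma)=(x\,|\,q_*\Gamma)$ for projective $q$, and $(\rho_*x\,|\,\Gamma)=(x\,|\,\rho^*\Gamma)$ for smooth projective $\rho$;
\item $(a(\gamma)\,|\,\Gamma)=\frac12\int_{\Gamma(\C)}\gamma$ for a smooth form $\gamma$;
\item for a Hermitian line bundle $\bar H$ with a non-zero rational section $\sigma$ on an integral $\Gamma$,
\begin{equation}\label{eq:bgs}
(x\cdot\hat c_1(\bar H)\,|\,\Gamma)=(x\,|\,\dv\sigma)-\int_{\Gamma(\C)}\log\|\sigma\|\,\omega(x).
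\end{equation}
\end{itemize}

An \emph{admissible lift} of $Z\in\CH^p(\mathcal X_K)$ is a class $\hat Z\in\aCH^p(\mathcal X)$ restricting to $Z$, with $\omega(\hat Z)=0$ and $(\hat Z\,|\,\Gamma)=0$ for all vertical $\Gamma$. By \eqref{eq:bgs}, the number $(\hat Z\,|\,\Gamma)$ then depends only on the class $\alpha\in\CH_{p-1}(\mathcal X_K)$ of the generic fiber of $\Gamma$. The \emph{Beilinson--Bloch pairing} $\langle Z,\alpha\rangle$ is this number. It is defined in \cite{Bei,Blo} when both classes have admissible lifts.

\subsection{Volumes}\label{ss:volumes}
Let $X$ be a smooth projective variety of dimension $n$, and let $D$ be a real divisor class. We use four standard results.
\begin{itemize}
\item[(V1)] If a closed positive current in $D$ is smooth on a dense Zariski open set $U$, with restriction $\omega$, then $\int_U\omega^n\le\vol(D)$ \cite[\S1.5]{BEGZ}.
\item[(V2)] Suppose two closed positive currents in $D$ are smooth on $U$, with restrictions $\omega$ and $\omega'$. If their potentials satisfy $\varphi'\le\varphi+O(1)$, then $\int_U\omega'^n\le\int_U\omega^n$ \cite[Theorem 1.16]{BEGZ}.
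\item[(V3)] If $D$ is big, then on a suitable modification of $X$ there is a nef $\Q$-class $N$ with $D-N$ pseudo-effective and $N^n$ as close as we like to $\vol(D)$ (Fujita). If $N,H$ are nef and $N^n>nN^{n-1}H$, then $N-H$ is big (Siu). See \cite[Theorems 11.4.4 and 2.2.15]{Laz}.
\item[(V4)] If $D$ has non-negative degree on all curves meeting a dense open set, then $D$ is pseudo-effective \cite{BDPP}.
\end{itemize}

\section{The height pairing on an abelian variety}\label{sec:fiber}

In this section $A$ is one abelian variety over $K$. For a morphism $\rho\colon Y\to A$, we also write $\bP$ for its pull-back to $Y\times A$.

\subsection{Vanishing of the local terms}

\begin{lemma}\label{lem:vanishing}
Let $\rho\colon Y\to A$ be a morphism from a projective variety of dimension $r+d+1$, and let $\bar H_1,\dots,\bar H_r$ be integrable adelic line bundles on $Y$. Let $W$ be a $d$-cycle on $A$ and $v$ a place. Let $\mu_W$ be the direct image on $Y_v^{\rm an}$ of the measure
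\[
c_1(\bar H_1)_v\cdots c_1(\bar H_r)_v\,c_1(\bP)_v^k\quad\text{on }(Y\times W)_v^{\rm an}.
\]
Then $\mu_W=0$.
\end{lemma}

\begin{proof}
By multilinearity we may assume that $W$ is effective and the $\bar H_i$ are nef. The map $1\times[n]$ commutes with the projection to $Y$. So \eqref{eq:scaling} and the projection formula give
\[
\mu_{[n]_*W}=n^k\mu_W .
\]
Now $\bP$ is the difference of the nef bundles $(p_1+p_2)^*\bar L$ and $p_1^*\bar L+p_2^*\bar L$. Moreover $2(p_1^*L+p_2^*L)-(p_1+p_2)^*L=(p_1-p_2)^*L$ is nef. Hence, for every effective $d$-cycle $W'$, the total variation of $\mu_{W'}$ is at most
\[
3^k\,H_1\cdots H_r\cdot(p_1^*L+p_2^*L)^k\cdot(Y\times W')=C\,(L^d\cdot W'),
\]
with $C$ independent of $W'$. For $W'=[n]_*W$ this gives
\[
n^{2d+1}\|\mu_W\|\le C\,n^{2d}\,(L^d\cdot W).
\]
Let $n\to\infty$.
\end{proof}

\begin{proposition}\label{prop:cut}\mbox{}
\begin{enumerate}
\item The pairing $(Z,W)$ is symmetric and depends only on the classes of $Z_{(1)}$ and $W_{(1)}$ in $\CH_d(A)$.
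\item Let $\rho\colon Y\to A$ be a morphism from a projective variety of dimension $r+d$, and let $\bar H_1,\dots,\bar H_r$ be integrable on $Y$. Put $Z=\rho_*(H_1\cdots H_r\cdot Y)$. Then
\[
\bar H_1\cdots\bar H_r\cdot\bP^{\,k}\cdot(Y\times W)=\bP^{\,k}\cdot(Z\times W).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r\ge1$, and let $\sigma$ be a non-zero rational section of $H_r$ on $Y$. Apply \eqref{eq:induction} on $Y\times W$. The functions $\log\|\sigma\|_v$ are pulled back from $Y_v^{\rm an}$, so all the integrals vanish by Lemma \ref{lem:vanishing}. Thus
\begin{equation}\label{eq:cut}
\bar H_1\cdots\bar H_r\cdot\bP^{\,k}\cdot(Y\times W)=\bar H_1\cdots\bar H_{r-1}\cdot\bP^{\,k}\cdot(\dv\sigma\times W).
\end{equation}

Take $r=1$, $Y\subset A$, and $\bar H_1$ trivial. We get $(\dv\sigma,W)=0$ for every rational function $\sigma$ on $Y$. The pairing is symmetric because $\bP$ is, so it factors through rational equivalence in both variables. By \eqref{eq:scaling}, $([n]_*Z,W)=n^k(Z,W)$. Hence $(Z_{(1)},W)=P(2^k)(Z,W)=(Z,W)$. This proves (1).

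Statement (2) follows from \eqref{eq:cut} by induction on $r$. The case $r=0$ is the projection formula.
\end{proof}

\subsection{Comparison with the Beilinson--Bloch pairing}

\begin{theorem}\label{thm:BB}
Let $Z\in\CH_d(A)$ have an admissible lift $\hat Z$ on a regular projective model $\cA$ of $A$. Then $\langle Z,\star W\rangle=(Z,W)$ for every $W\in\CH_d(A)$.
\end{theorem}

\begin{proof}
We may assume that $W$ is an integral subvariety.

\smallskip\noindent\textbf{Step 1: writing $\hat Z$ in terms of line bundles.}
Since $\cA$ is regular, its rational Chow groups are spanned by the components of the Chern characters of vector bundles. Let $\rho$ be the projection of the flag bundle of such a vector bundle. The pull-back of the Chern character by $\rho$ is a polynomial in first Chern classes, and some monomial in these classes has direct image $1$. So every class on $\cA$ is a combination of classes $\rho_*(c_1(H_1)\cdots c_1(H_r))$.

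The kernel of $\aCH(\cA)\to\CH(\cA)$ consists of the classes $a(\gamma)$ \cite{GS}. After choosing metrics we therefore have
\begin{equation}\label{eq:flags}
\hat Z=\sum_j c_j\,\rho_{j*}\bigl(\hat c_1(\bar H_{j,1})\cdots\hat c_1(\bar H_{j,r_j})\bigr)+a(\gamma).
\end{equation}
Here $c_j\in\Q$, and $\rho_j$ is a flag bundle over $\cA$ whose generic fiber $Y_j$ has dimension $r_j+d$.

\smallskip\noindent\textbf{Step 2: computing on a model of $\bP$.}
The adelic bundle $\bP$ is a limit of Hermitian $\Q$-line bundles $\bP_i$ on projective models $\mathcal N_i$ of $A\times A$. We may take the $\bP_i$ to be differences of nef approximations, with the same Archimedean metric as $\bP$. We may also assume that $p_1$ extends to a morphism $\mathcal N_i\to\cA$.

Write a multiple of $\cP_i$ as a difference of two very ample bundles. This embeds $\mathcal N_i$ in the regular scheme $\cA\times\mathbb P^{N}\times\mathbb P^{N'}$, to which $\bP_i$ extends as a Hermitian $\Q$-line bundle. Let $q$ be the projection of this scheme to $\cA$, and let $\Gamma_i$ be the closure of $A\times W$. Set
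\[
I_i=\bigl(q^*\hat Z\cdot\hat c_1(\bP_i)^k\,\big|\,\Gamma_i\bigr).
\]
Apply \eqref{eq:bgs} $k$ times. No integral appears, because $\omega(\hat Z)=0$. We obtain $I_i=(\hat Z\,|\,q_*\Gamma_i')$, where the generic fiber of $\Gamma_i'$ represents $c_1(\cP)^k\cdot(A\times W)$. Since $\hat Z$ is admissible,
\[
I_i=(-1)^d\,k!\,\langle Z,\star W\rangle\qquad\text{for all }i.
\]

\smallskip\noindent\textbf{Step 3: passing to the limit.}
On the other hand, \eqref{eq:flags} and the projection formula give
\[
I_i=\sum_jc_j\,\bar H_{j,1}\cdots\bar H_{j,r_j}\cdot\bP_i^{\,k}\cdot(Y_j\times W)+\frac12\int_{(A\times W)(\C)}p_1^*\gamma\wedge c_1(\bP)^k .
\]
By \eqref{eq:poincare}, every monomial of $c_1(\bP)^k$ has degree $k=2d+1$ in the second variable. As $W$ has real dimension $2d$, the integral is zero.

When $i\to\infty$, the intersection numbers converge to those with $\bP$ in place of $\bP_i$. By Proposition \ref{prop:cut}(2) and the restriction of \eqref{eq:flags} to the generic fiber, the limit is $\bP^{\,k}\cdot(Z\times W)=(-1)^dk!\,(Z,W)$. Comparing with Step 2 proves the theorem.
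\end{proof}

\section{The Archimedean curvature of the height pairing}\label{sec:curv}

We return to the abelian scheme $A\to S$. For a family $Z=\sum c_i[\rho_i\colon Y_i\to A]$, write $\int_{Z/S}$ for the fiber integral $\sum c_i\int_{Y_i/S}\rho_i^*$.

\begin{lemma}\label{lem:zeta}
Let $\eta\in H^k(A_s,\C)$. Up to a sign depending only on conventions, the $\eta$-component of $\zeta_Z$ is the $1$-form $\zeta_Z(\eta)=\int_{Z/S}\eta$. If $\eta$ has Hodge type $(a,b)$, then at the point $s$ the form $\zeta_Z(\eta)$ has type $(1,0)$ if $(a,b)=(d+1,d)$, has type $(0,1)$ if $(a,b)=(d,d+1)$, and vanishes otherwise.
\end{lemma}

\begin{proof}
Flat forms of degree $k$ satisfy $[n]^*\eta=n^k\eta$. So the fiber integral does not change when $Z$ is replaced by $Z_{(1)}$, and we may assume that $Z$ is fiberwise homologically trivial.

Trivialize $A$ and the $Y_i$ smoothly near $s$. Then $Z_t$ is the image of a fixed smooth cycle under maps to $\mathbb T$ depending smoothly on $t$. Choose a rational chain bounding $Z_s$. Adding the chain swept out along a path from $s$ to $t$, we get a chain $\Gamma_t$ bounding $Z_t$.

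The Hodge filtration of a torus is represented by invariant forms. Hence the flat coordinates of $\nu_Z(t)$ are the integrals $\int_{\Gamma_t}\eta$ of invariant forms. By Fubini's theorem their differentials are the fiber integrals $\int_{Z/S}\eta$.

Finally, the flat form $\eta$ has type $(a,b)$ along $A_s$, so its fiber integral has type $(a-d,b-d)$ at $s$.
\end{proof}

For two families $Z=\sum c_i[Y_i]$ and $W=\sum c'_j[Y'_j]$, define
\[
\bB(Z,W)=\frac{(-1)^d}{k!}\sum_{i,j}c_ic_j'\,\bigl\langle\underbrace{\bP,\dots,\bP}_{k}\bigr\rangle_{Y_i\times_SY_j'/S}.
\]
The relative dimension is $2d=k-1$, so Theorem \ref{thm:deligne} applies. We extend the definition bilinearly to real coefficients. For increasing multi-indices $I,J$, put $\eta_{IJ}=e_I\wedge\bar e_J$, with the basis $e_j$ of Section \ref{ss:canonical}.

\begin{theorem}\label{thm:bundle}
The height function of $\bB(Z,W)$ is $s\mapsto(Z_s,W_s)$. Its Archimedean metric is smooth, and its curvature at $s$ is
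\[
\omega(Z,W)=i\sum_{|I|=d+1,\ |J|=d}\Bigl(\zeta_Z(\eta_{IJ})\wedge\overline{\zeta_W(\eta_{IJ})}+\zeta_W(\eta_{IJ})\wedge\overline{\zeta_Z(\eta_{IJ})}\Bigr).
\]
In particular $\omega_Z:=\omega(Z,Z)$ is semipositive, and $\ker\omega_Z=\ker\zeta_Z$.
\end{theorem}

\begin{proof}
The first two assertions follow from Theorem \ref{thm:deligne}. It remains to integrate $c_1(\bP)^k$ along the fibers of $Z\times_SW$.

Expand the $k$-th power of \eqref{eq:poincare}. The terms with $a$ factors from $\sum e_j'\wedge\bar e_j''$ and $b$ factors from $\sum e_j''\wedge\bar e_j'$ add up to
\[
k!\,i^k\,(-1)^{\frac{a(a-1)}2+\frac{b(b-1)}2+bk}\sum_{|I|=a,\ |J|=b}p_1^*\eta_{IJ}\wedge p_2^*\overline{\eta_{IJ}} .
\]
The fiber integral of $p_1^*\eta_{IJ}\wedge p_2^*\overline{\eta_{IJ}}$ is $\zeta_Z(\eta_{IJ})\wedge\overline{\zeta_W(\eta_{IJ})}$. By Lemma \ref{lem:zeta}, only $(a,b)=(d+1,d)$ and $(a,b)=(d,d+1)$ contribute.

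For $(a,b)=(d+1,d)$ the sign is $(-1)^{d^2+d}=1$, and $i^k=(-1)^di$. After multiplication by $(-1)^d/k!$, this gives the first half of the formula. The terms with $(a,b)=(d,d+1)$ are the complex conjugates, and they give the second half.

The forms $\zeta_Z(\eta_{IJ})$ in the sum have type $(1,0)$, so $\omega_Z\ge0$. Together with their conjugates they are all the non-zero components of $\zeta_Z$, so the kernels agree.
\end{proof}

\begin{remark}
The metric of $\bB(Z,W)$ at infinity is the Archimedean height pairing. Indeed, $k$ general rational sections of $\cP$ on $A\times_SW$ cut out a cycle whose projection $W_s'$ represents $(-1)^dk!\,{\star W_s}$. The star product of their Green currents projects to a Green current for $W'_s$ with zero curvature. Its integral over $Z_s$ is $-\log\|\cdot\|^2$ of the corresponding section of the Deligne pairing. So Lemma \ref{lem:approx}(2) describes the Archimedean pairing of $Z_s$ and $W'_s$ along degenerations with any number of parameters, up to an arbitrarily small logarithmic error.
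\end{remark}

\section{The height inequality}\label{sec:ineq}

\subsection{Adelic line bundles with semipositive curvature}
The next proposition asks for positivity at one Archimedean place only.

\begin{proposition}\label{prop:dichotomy}
Let $n=\dim S\ge1$, and let $\bar M$ be an $\R$-linear combination of adelic line bundles on $S$. Suppose that its metric on $S(\C)$ is smooth, with curvature $\omega\ge0$. The following are equivalent:
\begin{enumerate}
\item $\omega^n$ is not identically zero;
\item there are $\delta,C>0$ and a dense open set $U\subset S$ such that $h_{\bar M}\ge\delta h-C$ on $U(\Qb)$.
\end{enumerate}
If $S$ is a curve and $h$ is attached to a class of degree one, then $h_{\bar M}(s)/h(s)\to\int_{S(\C)}\omega$ as $h(s)\to\infty$.
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{lem:approx}. Choose an ample class $H$ on $S_1$ such that $H-E$ and $H-M_1-3E$ are ample. For the equivalence we may take $h=h_H+O(1)$. By Lemma \ref{lem:approx}(3), the class $H-(M_\eps+\eps E)$ is pseudo-effective for every $\eps$.

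Let $\theta_\eps$ and $\theta_E$ be the curvatures of the smooth metrics on $M_\eps$ and $\mathcal O(E)$, so that $\ddc g_E=\theta_E-[E]$. Put
\[
\varphi_\eps=-\log\bigl(\|\cdot\|^2/\|\cdot\|_\eps^2\bigr)-\eps g_E .
\]
On $S(\C)$ we have $\theta_\eps+\eps\theta_E+\ddc\varphi_\eps=\omega$, and
\begin{equation}\label{eq:sandwich}
-2\eps g_E-O(1)\le\varphi_\eps\le O(1).
\end{equation}
By the upper bound, $\varphi_\eps$ extends to a $(\theta_\eps+\eps\theta_E)$-plurisubharmonic function on $S_\eps(\C)$. So $\omega$ extends to a closed positive current $\Omega_\eps$ in the class $M_\eps+\eps E$. By (V1),
\[
V:=\int_{S(\C)}\omega^n\le\vol(M_\eps+\eps E).
\]

\smallskip\noindent(1)$\Rightarrow$(2). Here $V>0$. Fix a rational $t$ with $0<t\le V/(4nH^n)$, and then fix $\eps\le\min(1,t/4)$. By (V3) there is a nef class $N$ on a modification of $S_\eps$, with $M_\eps+\eps E-N$ pseudo-effective and $N^n\ge V/2$. Since $H-N$ is pseudo-effective and both classes are nef, $N^{n-1}H\le H^n$. Hence $N^n>ntN^{n-1}H$, and $N-tH$ is big. Therefore
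\[
M_\eps-\eps E-\tfrac t2H=(M_\eps+\eps E-N)+(N-tH)+\bigl(\tfrac t2H-2\eps E\bigr)
\]
is big. A height attached to a big class is bounded below on a dense open set. On that set, Lemma \ref{lem:approx}(1) gives
\[
h_{\bar M}\ge h_{M_\eps}-\eps h_E-O(1)\ge\tfrac t2h_H-O(1).
\]

\smallskip\noindent(2)$\Rightarrow$(1). Fix $\eps<\min(1,\delta/2)$. By Lemma \ref{lem:approx}(1), the height attached to $M_\eps+\eps E-\delta H$ is bounded below on $U(\Qb)$. So this class has non-negative degree on each curve meeting $U$, and it is pseudo-effective by (V4). As $\delta H-2\eps E$ is big, so is $M_\eps-\eps E$.

Hence there is a K\"ahler current $\Theta=\theta_\eps-\eps\theta_E+\ddc\psi$ with $\psi\le0$, smooth on a dense Zariski open set $U'\subset S$. The positive current $\Theta+2\eps[E]$ lies in the class $M_\eps+\eps E$ and has potential $\psi-2\eps g_E$. By \eqref{eq:sandwich}, this potential is at most $\varphi_\eps+O(1)$. Now (V2) gives $V\ge\int_{U'}\Theta^n>0$.

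\smallskip
Finally, let $S$ be a curve. By \eqref{eq:sandwich}, the mass of $\Omega_\eps$ on the boundary lies between $0$ and $2\eps\deg E$. Thus $|V-\deg M_\eps|\le\eps\deg E$. On a curve, $h_D/h\to\deg D$ for every divisor $D$. By Lemma \ref{lem:approx}(1), all limit values of $h_{\bar M}/h$ lie within $2\eps\deg E$ of $V$. Let $\eps\to0$.
\end{proof}

\subsection{The non-degenerate locus}
Let $\Lambda$ be as in the introduction. We say that a set $X\subset S(\Qb)$ is \emph{good} if there are $\delta,C>0$ such that
\[
\hh(Z_s)\ge\bigl(\delta h(s)-C\bigr)|Z|^2\qquad\text{for all }s\in X,\ Z\in\Lambda_\R .
\]
Subsets and finite unions of good sets are good, and finite sets are good.

\begin{theorem}\label{thm:main}\mbox{}
\begin{enumerate}
\item There is $C>0$ with $|(Z_s,W_s)|\le C\,h(s)\,|Z|\,|W|$ for all $s\in S(\Qb)$ and $Z,W\in\Lambda_\R$.
\item An irreducible subvariety $T\subset S$ of positive dimension has a good dense open subset if and only if it is not degenerate.
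\item The set $S^{\deg}$ is a finite union of degenerate subvarieties, and its complement is good.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Apply the bound $|h_{\bar M}|\le Ch$ to the bundles $\bB(Z,W)$, with $Z$ and $W$ in a basis of $\Lambda$.

(2) Restrict the abelian scheme and the families to the smooth locus of $T$. By Theorem \ref{thm:bundle}, $T$ is degenerate exactly when $\omega_Z^{\dim T}$ vanishes identically on it for some non-zero $Z\in\Lambda_\R$. In that case no dense open subset of $T$ is good, by Proposition \ref{prop:dichotomy} applied to $\bB(Z,Z)$.

Suppose now that $T$ is not degenerate. For each unit vector $Z\in\Lambda_\R$, the same proposition gives a dense open set $U_Z\subset T$ on which $\hh(Z_s)\ge\delta_Zh(s)-C_Z$. If $Z'$ is another unit vector, then by (1)
\[
|\hh(Z'_s)-\hh(Z_s)|=|(Z_s'-Z_s,Z_s'+Z_s)|\le2C\,|Z'-Z|\,h(s).
\]
So on $U_Z$ the inequality holds with $\delta_Z/2$ for all $Z'$ in a neighborhood of $Z$. Finitely many of these neighborhoods cover the unit sphere. The intersection of the corresponding sets $U_Z$ is good.

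(3) We claim that every closed subset of $S$ is the union of a good set and finitely many degenerate subvarieties. By Noetherian induction it suffices to treat an irreducible closed set $T$, assuming the claim for its proper closed subsets. If $T$ is a point or is degenerate, there is nothing to prove. Otherwise (2) gives a good dense open subset, and the induction hypothesis applies to its complement.

Thus there are degenerate subvarieties $T_1,\dots,T_m$ such that $S\setminus\bigcup T_j$ is good. Let $T$ be any degenerate subvariety. If it were not contained in $\bigcup T_j$, it would have a good dense open subset, contradicting (2). Hence $S^{\deg}=\bigcup T_j$.
\end{proof}

Theorem \ref{thm:B} follows.

\section{Application to the specialization of algebraic cycles}\label{sec:app}

\subsection{Rational equivalence}

\begin{corollary}\label{cor:spec}
There is $c>0$ such that $\Lambda\to\CH_d(A_s)$ is injective for all $s\in(S\setminus S^{\deg})(\Qb)$ with $h(s)>c$.

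The same holds for families of homologically trivial $d$-cycles on a fiber product $X=C_1\times_S\dots\times_SC_m$ of smooth projective curves of positive genus, with $S^{\deg}$ defined by their normal functions on $X$.
\end{corollary}

\begin{proof}
If $Z\ne0$ and $Z_s$ is rationally trivial, then $\hh(Z_s)=0$ by Proposition \ref{prop:cut}. By Theorem \ref{thm:main}, this forces $h(s)\le C/\delta$.

For the second statement, choose a line bundle $D_j$ of relative degree $n_j>0$ on $C_j$, and map $C_j$ to its Jacobian $J_j$ by $x\mapsto n_jx-D_j$. This map is injective on the rational homology of each fiber. By the K\"unneth formula, so is $X\to A=\prod J_j$. The Abel--Jacobi map commutes with direct images, so a family on $X$ and its image on $A$ have the same degenerate subvarieties. Apply the first statement to the images.
\end{proof}

Over a curve the hypothesis involves only rational combinations, and we get the analogue of Silverman's limit formula \cite{Sil}.

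\begin{corollary}\label{cor:curve}
Let $S$ be a curve, and let $h$ be attached to a class of degree one. For any two families $Z,W$,
\[
\lim_{h(s)\to\infty}\frac{(Z_s,W_s)}{h(s)}=\int_{S(\C)}\omega(Z,W).
\]
If $\zeta_Z\not\equiv0$ for every non-zero $Z\in\Lambda$, then $S^{\deg}=\emptyset$.
\end{corollary}

\begin{proof}
For $Z=W$ the limit is given by Proposition \ref{prop:dichotomy}. The general case follows by polarization.

Let $\mathbb H$ be the local system of the spaces $H_k(A_s,\Q)$. The monodromy of the flat coordinates of $\nu_Z$ defines a $\Q$-linear map $\Lambda\to H^1(S(\C),\mathbb H)$. Its real extension sends $Z$ to the de Rham class of $\zeta_Z$.

If $S$ is degenerate, then $\zeta_Z\equiv0$ for some non-zero $Z\in\Lambda_\R$. So the map has a kernel over $\R$, hence over $\Q$. Take a non-zero $Z\in\Lambda$ in the kernel. Normal functions of cycles are admissible, and an admissible normal function with zero rational class has a multiple which is a constant section of the Jacobian of the fixed part \cite{Sai}. Thus $\zeta_Z\equiv0$, contrary to the hypothesis.
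\end{proof}

\subsection{Algebraic equivalence}

\begin{lemma}\label{lem:alg}
Let $Z$ be an algebraically trivial $d$-cycle on an abelian variety $A$ over $\Qb$, with torsion Abel--Jacobi image. Then $\hh(Z)=0$.
\end{lemma}

\begin{proof}
Write $Z=\Gamma_*D$, where $D$ is a divisor of degree zero on a smooth projective curve $T$, and $\Gamma$ is a $(d+1)$-cycle on $T\times A$ whose components are flat over $T$. Let $\bar N$ be the Deligne pairing of $k$ copies of $\bP$ for $\Gamma\times Z\to T$.

The class of $N$ is the image of $Z$ under a correspondence. So it has degree zero and torsion Abel--Jacobi image, and $N$ is torsion by Abel's theorem. Give $H=\mathcal O(D)$ an adelic metric with zero curvature at every place, which exists because $\deg D=0$ \cite{Zha93}. By Proposition \ref{prop:cut}(2) and the projection formula,
\[
\bP^{\,k}\cdot(Z\times Z)=\bar H\cdot\bP^{\,k}\cdot(\Gamma\times Z)=\bar H\cdot\bar N .
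\]
The last number vanishes, by \eqref{eq:induction} applied to a trivializing section of a multiple of $N$.
\end{proof}

\begin{corollary}\label{cor:griffiths}
Suppose that the normal functions of $\Lambda$ take values in the Jacobian of a subvariation $\mathbb V$ of the variation of Hodge structure $H_k(A_s,\Q)$. Let $s\in(S\setminus S^{\deg})(\Qb)$ have sufficiently large height, and assume that $\mathbb V_s$ has no non-zero sub-Hodge structure of level one. Then $\Lambda$ injects into $\CH_d(A_s)$ modulo algebraic equivalence.
\end{corollary}

\begin{proof}
Suppose that $Z_s$ is algebraically trivial. Its Abel--Jacobi image lies in the Jacobian of a sub-Hodge structure of level one, and also in that of $\mathbb V_s$. These two subtori have finite intersection, so the image is torsion. By Lemma \ref{lem:alg}, $\hh(Z_s)=0$. By Theorem \ref{thm:main}, $Z=0$ once $h(s)>C/\delta$.
\end{proof}

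The assumption on $\mathbb V_s$ holds, for instance, when $3\le k\le g$, $\mathbb V$ is the primitive part, and $A_s$ has Mumford--Tate group $\mathrm{GSp}_{2g}$.

\begin{example}
Non-degeneracy can be checked with the Betti rank formula of \cite{GZ}. It implies the following. Let $\mathbb V$ be irreducible, with simple algebraic monodromy group and generically finite period map, and suppose that $\operatorname{rank}\mathbb V\ge2\dim S$. Then the derivative of any non-torsion admissible normal function in $\mathbb V$ is generically injective.

Take for $S$ a smooth variety, dominant and generically finite over the moduli space of cubic threefolds. Let $Z$ be the Fano surface $F$ of lines, embedded in the intermediate Jacobian. Here $\dim S=10$, $g=5$ and $d=2$. The primitive part $\mathbb V$ of $H_5$ has rank $132$ and monodromy Zariski dense in the image of $\mathrm{Sp}_{10}$. The primitive part of $\nu_Z$ is non-torsion by \cite{CNP}. So $S$ is not degenerate. Hence the height of $F-[-1]_*F$ has the Northcott property on a dense open subset of $S$, and on that subset the cycle has infinite order outside a set of bounded height.
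\end{example}

We end with a question suggested by the theorems of Tate \cite{Tate}, DeMarco--Mavraki \cite{DM} and Cao \cite{Cao}.

\begin{question}\label{q:tate}
Let $S$ be a curve. Does $\bB(Z,W)$ extend to the smooth compactification of $S$, with a continuous metric at every place? If so, $(Z_s,W_s)$ differs from a Weil height on the compactification by a bounded function.
\end{question}

\end{document}
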